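\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\as}{asdim}
\DeclareMathOperator{\hdim}{hdim}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{defn}{Definition}

\begin{document}

\title[The sharp Hurewicz inequality for asymptotic dimension]{The sharp Hurewicz inequality for asymptotic dimension, with applications to mapping class, Coxeter and arithmetic groups}
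\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{asymptotic dimension, homological dimension, mapping class groups, Coxeter groups, arithmetic groups}

\begin{abstract}
We show that a bornologous map $X\to Y$ of asymptotic dimension at most $n$ gives $\as X\le\as(Y\times\R^n)$. This bound is attained for every $Y$ and $n$. For $n\ge1$ and $\as Y<\infty$ it equals $n$ plus a coarse homological dimension of $Y$. It follows that the asymptotic dimension of a countable group, if finite, exceeds its homological dimension by at most one. As applications we show that asymptotic dimension equals virtual cohomological dimension for mapping class groups, Coxeter groups and arithmetic subgroups of semisimple groups.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Hurewicz, a map of compacta with at most $n$-dimensional fibers lowers dimension by at most $n$. Bell and Dranishnikov \cite{BD06} proved the counterpart for Gromov's asymptotic dimension, for Lipschitz maps on geodesic spaces. Brodskiy, Dydak, Levin and Mitra removed these two restrictions. Call $f:X\to Y$ \emph{bornologous} if $d(fx,fx')\le\rho(d(x,x'))$ for some nondecreasing \emph{control function} $\rho$. Write $\as f\le n$ if for every $R$ the sets $f^{-1}(B_R(y))$, $y\in Y$, satisfy $\as\le n$ uniformly.

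\begin{thm}\cite{BDLM}
If $f:X\to Y$ is a bornologous map of metric spaces and $\as f\le n$, then $\as X\le\as Y+n$.
\end{thm}

For compacta, the projection $Y\times[0,1]^n\to Y$ shows that the Hurewicz bound is sharp for every base. This argument fails on the large scale: Dranishnikov \cite{Dr09} constructed a space $Y$ of bounded geometry with $\as(Y\times\R)=\as Y<\infty$. We determine the best bound for every base. It involves a coarse homological dimension $\hdim Y\le\as Y$, defined in Section 2.

\medskip
\noindent{\bf Theorem \ref{Hurewicz}.} {\em Let $f:X\to Y$ be a bornologous map of metric spaces with $\as f\le n$. Then $\as X\le\as(Y\times\R^n)$. If $n\ge1$ and $\as Y<\infty$, then $\as(Y\times\R^n)=\hdim Y+n$.}
\medskip

The projection $Y\times\R^n\to Y$ attains this bound. The bound is never worse than $\as Y+n$, and it is strictly better when $Y$ is Dranishnikov's space and $n\ge1$. It is also easier to compute, since $\hdim G=\cd G$ for a group $G$ of type $FP$. For group actions the same proof gives a bound in which each stabilizer is added only to the dimension of its own cell.

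\medskip
\noindent{\bf Theorem \ref{action}.} {\em Let a countable group $G$ with $\as G<\infty$ act on an acyclic CW complex by permuting its cells. Then $\as G\le\sup_\sigma\big(\dim\sigma+\max\{1,\as G_\sigma\}\big)$.}
\medskip

Bounds of this shape were known for actions on trees \cite{Dr08,Ts}.

Dranishnikov \cite{Dr09} raised the question whether $\as G=\cd G$ for torsion-free finitely presented groups of finite asymptotic dimension. For $G$ virtually of type $FP$ the inequality $\vcd G\le\as G$ is known \cite{Dr09}. Equality holds for virtually torsion-free hyperbolic groups \cite{BM,BL} and for mapping class groups of genus at most two \cite{BF}. For general mapping class groups the best previous upper bound is quadratic in the genus \cite{BHS}; see also \cite{HS}. For Coxeter groups there are combinatorial upper bounds \cite{DJ,Dr08,Ts2}, and for arithmetic groups the dimension of the symmetric space is an upper bound \cite{CG,Ji}.

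Theorem \ref{Hurewicz} gives $\as G\le\vcd G+1$ whenever $\as G<\infty$. In the fourth section we remove the additive constant for spaces with a suitable combing. In the last section we prove an extension theorem and treat arithmetic groups. Together these give the following.

\medskip
\noindent{\bf Corollary \ref{mcg} and Theorem \ref{arithmetic}.} {\em The equality $\as G=\vcd G$ holds for mapping class groups of orientable surfaces of finite type, for finitely generated Coxeter groups, and for arithmetic subgroups of semisimple $\Q$-groups. In particular $\as\Mod(S_g)=4g-5$ for $g\ge2$, and $\as\SL_n(\Z)=n(n-1)/2$.}
\medskip

We do not settle Dranishnikov's question in general. For an arbitrary group of type $FP$ and finite asymptotic dimension, the values $\cd G$ and $\cd G+1$ both remain possible.

The closest earlier work is \cite{Dr09}. The idea of lowering a finite asymptotic dimension by obstruction theory with bounded cochains comes from Section 3 of that paper, and our Lemma \ref{lower} follows its scheme. An estimate of $\as(Y\times\R)$ by coarse cohomological dimension is invoked in passing in Section 4 of its arXiv version, but we are not aware of a published proof. Our main new tool is a criterion for $\as\le n$ in terms of circle-valued cochains, which passes from the fibers of a map to its domain.

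\section{Asymptotic Dimension and Chains}

We allow infinite distances. A family of spaces then satisfies $\as\le n$ uniformly exactly when its disjoint union, with distinct members infinitely far apart, has $\as\le n$. The theorem of \cite{BDLM} holds in this setting with the same proof. Countable groups carry proper left-invariant metrics.

Each of the following conditions is equivalent to $\as X\le n$; see \cite{BD08}.
\begin{enumerate}
\item For every $r$, $X$ is covered by $n+1$ uniformly bounded $r$-disjoint families.
\item For every $r$, $X$ has a uniformly bounded partition such that each set of diameter $\le r$ meets at most $n+1$ members.
\end{enumerate}

Let $C_k(X;r)$ be the free abelian group on the tuples $t=(x_0,\dots,x_k)$ of diameter $\le r$, with the usual boundary and augmentation. A map between chain groups with given bases is \emph{bounded} if, in each degree, the images of the basis elements have uniformly bounded $\ell^1$-norm. A map $C_*(X;r)\to C_*(X;s)$ is \emph{local} if there is a $c$ such that all points occurring in the image of a tuple $t$ lie within $c$ of every entry of $t$.

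\begin{defn}
We write $\hdim X\le m$ if for every $r$ there are an $s$ and a bounded, local, augmentation-preserving chain map $\Phi:C_*(X;r)\to C_*(X;s)$ that vanishes in degrees $>m$.
\end{defn}

This is a coarse invariant. It is a bounded variant of the coarse cohomological dimensions studied in \cite{Dr09} and \cite{Ma}. For any bounded, local, augmentation-preserving chain map $\Phi$, define $ht$ inductively as the cone from $x_0$ over the cycle $t-\Phi t-h\partial t$. Then $h$ is bounded and local, after increasing $s$, and
\begin{equation}\label{homotopy}
t-\Phi t=\partial ht+h\partial t.
\end{equation}

An \emph{$(r,\epsilon)$-projection of dimension $\le n$} is a partition of unity $\mu=(\mu_v)$ on $X$ with three properties. The sets $U_v=\{\mu_v>0\}$ are nonempty and uniformly bounded. Each set of diameter $\le r$ meets at most $n+1$ of them. Finally, $\|\mu(x)-\mu(x')\|_1\le\epsilon$ when $d(x,x')\le r$.

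If $\as X\le n$, such projections exist for all $r$ and $\epsilon$: take a partition $\{V\}$ as in (2) for the scale $2R+r$, with $R$ large, and normalize the functions $\max\{0,R-d(x,V)\}$. We regard $\mu$ as a map to the complex $K$ whose simplices are the sets of indices $v$ for which the $U_v$ all meet one set of diameter $\le r$. Thus $\dim K\le n$, and we give $K$ the $\ell^1$-metric.

Order the vertices of $K$. Choose points $y_v\in U_v$, and vertices $\gamma(x)$ with $x\in U_{\gamma(x)}$. Writing oriented simplices of $K$ as wedge products of vertices, define on $C_k(X;r)$
\begin{gather*}
\gamma_\#t=\gamma(x_0)\wedge\dots\wedge\gamma(x_k),\qquad \mu_\#t=\mu(x_0)\wedge\dots\wedge\mu(x_k),\\
\Pi t=\sum_i(-1)^i\mu(x_0)\wedge\dots\wedge\mu(x_i)\wedge\gamma(x_i)\wedge\dots\wedge\gamma(x_k).
\end{gather*}
The coordinates of $\mu(x)$ sum to $1$, so $\mu_\#$ is a chain map to the real chains of $K$. Moreover
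\begin{equation}\label{prism}
\gamma_\#-\mu_\#=\partial\Pi+\Pi\partial,\qquad\|\Pi t\|_1\le k+1,\qquad\|\mu_\#t\|_1\le\epsilon^k.
\end{equation}
For the last estimate, subtract $\mu(x_0)$ from the other factors. Let $\lambda$ be the chain map that sends a simplex $v_0<\dots<v_k$ of $K$ to $(y_{v_0},\dots,y_{v_k})$.

\begin{Proposition}\label{basic}
We have $\hdim X\le\as X$. If $\hdim X=0$, then $\as X=0$.
\end{Proposition}

\begin{proof}
For the first claim take $\Phi=\lambda\gamma_\#$. If $\Phi$ vanishes in degree $1$, then $\Phi(x)=\Phi(x')\ne0$ whenever $d(x,x')\le r$. By locality the $r$-connected components of $X$ are uniformly bounded.
\end{proof}

\begin{Proposition}\label{groups}
For a countable group $G$, $\hdim G$ is at most the homological dimension $\hd G$. If $G$ is of type $FP$, then $\hdim G=\cd G$.
\end{Proposition}

\begin{proof}
Let $B=\bigcup_rC_*(G;r)$ be the bar resolution. Each $C_k(G;r)$ is a finitely generated free $\Z G$-module, so equivariant maps on it are bounded and local.

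Let $n=\hd G<\infty$. Then $B_n/\partial B_{n+1}$ is flat. By Lazard's theorem, the map to it from the finitely presented module $C_n(G;r)/\partial C_{n+1}(G;r)$ factors through a free module, and so lifts to $B_n$. We get an equivariant $\psi:C_n(G;r)\to B_n$ with $\psi\partial=0$ and $\partial\psi=\partial$. Let $\Phi$ be the inclusion in degrees $<n$, $\psi$ in degree $n$, and zero above. This gives $\hdim G\le n$.

Now let $G$ be of type $FP$ with $\cd G=n$. Take a resolution $P$ of $\Z$ by finitely generated free modules, and equivariant chain maps $\alpha:P\to B$ and $\beta:B\to P$ with $1-\beta\alpha=\partial h'+h'\partial$. Choose $r$ so that $\alpha$ maps $P_{\le n}$ into $C_*(G;r)$. Suppose $\hdim G<n$, and take $\Phi$ and $h$ as in \eqref{homotopy}. Every finitely supported $n$-cocycle $z$ on $P$ then satisfies $z=\delta(z\beta h\alpha+zh')$. This primitive is finitely supported, by locality. Hence $H^n(G;\Z G)=0$, contrary to \cite[VIII.6.7]{Br}.
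\end{proof}

A \emph{radial structure} on $X$ consists of maps $\ell:X\to[0,\infty)$ and $S_j:X\to X$, $j=0,1,\dots$, with a common control function $\rho$, and a constant $C$, such that $S_0$ is the identity and
\[
d(S_jx,S_{j+1}x)\le C\ \text{ for all }j,\qquad |\ell(S_jx)-\ell(x)+j|\le C\ \text{ for }j\le\ell(x).
\]
Its \emph{levels} are the sets $Z_i=\{x:|\ell(x)-i|\le C+1\}$, $i=0,1,\dots$. The next proposition says that the levels have smaller homological dimension than $X$.

\begin{Proposition}\label{levels}
Let $X$ have a radial structure and $\hdim X\le n$, where $n\ge1$. For every $r$ there is an $i_0$ such that $Z=\bigsqcup_{i\ge i_0}Z_i$ admits a bounded, local, augmentation-preserving chain map $C_*(Z;r)\to C_*(Z;s)$ that vanishes in degrees $\ge n$.
\end{Proposition}

\begin{proof}
Take $\Phi$ on $C_*(X;\rho(r)+C)$ vanishing in degrees $>n$, with locality constant $c$. Put $a=C+1+\rho(c)$. Choose integers $J>2a+C$ and $i_0\ge J+C+1$. Let $Q$ be the sum of the prism operators between $S_j$ and $S_{j+1}$ for $0\le j<J$. It maps $C_*(X;r)$ to $C_{*+1}(X;\rho(r)+C)$, and $\partial Q+Q\partial=1-S_J$.

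Fix $i\ge i_0$. Let $\pi$ delete the tuples whose first entry has $\ell<i-a$, and fix all other tuples. On $C_*(Z_i;r)$ we have $\pi\Phi=\Phi$ and $\pi\Phi S_J=0$. Hence
\[
\Psi:=\Phi-\partial(\pi\Phi Q)-(\pi\Phi Q)\partial=(\pi\partial-\partial\pi)\Phi Q.
\]
The first expression shows that $\Psi$ is an augmentation-preserving chain map. It is bounded and local, with constants independent of $i$. The second shows that $\Psi$ vanishes in degrees $\ge n$. Compose $\Psi$ with a map that moves the points of its image a uniformly bounded distance into $Z_i$.
\end{proof}

The space $Y\times[0,\infty)$ has an evident radial structure whose levels are coarsely equivalent to $Y$. It has $\hdim\ge1$ by Proposition \ref{basic}. Thus $\hdim(Y\times[0,\infty))\ge\hdim Y+1$, and by induction
\begin{equation}\label{product}
\as(Y\times\R^n)\ge\hdim(Y\times[0,\infty)^n)\ge\hdim Y+n.
\end{equation}

\section{The Sharp Hurewicz Theorem}

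Let $\T=\R/\Z$, normed by the distance to $0$. A \emph{$k$-cochain at scale $r$} is a homomorphism $b:C_k(X;r)\to\T$. We put $\delta b=b\partial$, and $\|b\|_r=\sup|b(t)|$ over the tuples of diameter $\le r$. The \emph{support} of $b$ is the set of entries of the tuples on which $b\ne0$.

\begin{defn}
Let $k\ge1$. The space $X$ satisfies $(A_k)$ if for all $r,\epsilon>0$ there are $s\ge r$ and $\eta>0$ with the following property. For every $k$-cochain $b$ at scale $s$ with $\|\delta b\|_s\le\eta$, there is a $(k-1)$-cochain $w$ at scale $r$ with
\[
\|b-\delta w\|_r\le\epsilon\qquad\text{and}\qquad\supp w\subset N_s(\supp b).
\]
\end{defn}

We may always increase $s$ and decrease $\eta$. The first two lemmas show that these conditions detect asymptotic dimension. The third transfers them from the fibers to the whole space.

\begin{Lemma}\label{necessary}
Let $k\ge1$. If $\hdim X<k$ or $\as X\le k$, then $X$ satisfies $(A_k)$.
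\end{Lemma}

\begin{proof}
By \eqref{homotopy} we have $b=b\Phi+\delta(bh)+(\delta b)h$ at scale $r$, provided $s$ is large. The last term has norm $\le\epsilon/2$ if $\eta$ is small. If $\hdim X<k$, choose $\Phi$ vanishing in degree $k$ and put $w=bh$.

If $\as X\le k$, take an $(r,\epsilon)$-projection $\mu:X\to K$ of dimension $\le k$, where we may assume $\epsilon\le1$. Put $\Phi=\lambda\gamma_\#$. Lift $b\lambda$ to a real $k$-cochain $z$ on $K$ with $|z|\le1/2$. Since $\dim K\le k$, $z$ is a cocycle. So \eqref{prism} gives $z\gamma_\#=z\mu_\#+\delta(z\Pi)$, with $|z\mu_\#|\le\epsilon/2$. Put $w=bh+z\Pi$ modulo $\Z$.

In both cases $\supp w$ lies within a distance of $\supp b$ that does not depend on $b$.
\end{proof}

\begin{Lemma}\label{lower}
Let $N\ge2$. If $\as X\le N$ and $X$ satisfies $(A_{N-1})$, then $\as X\le N-1$.
\end{Lemma}

\begin{proof}
A constant $\Lambda\ge1$ depending only on $N$ will be specified in Step 2. Given $r$, make the following choices in order.
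\begin{itemize}
\item An $(r,\frac1{2N\Lambda})$-projection $\nu:X\to L$ of dimension $\le N$, with its points $y_v$ and chain map $\lambda$.
\item A bound $r_1$ for the diameters of the sets $\{y_v:v\in\tau\}$, where $\tau$ is a simplex of $L$.
\item Numbers $s\ge r_1$ and $\eta\le1/4$ given by $(A_{N-1})$ for $r_1$ and $\epsilon=\frac1{4N+4}$.
\item A $(6s,\eta)$-projection $\mu:X\to K$ of dimension $\le N$, with its sets $U_v$ and maps $\gamma$ and $\Pi$.
\end{itemize}
Then $g(v)=\gamma(y_v)$ defines a simplicial map $g:L\to K$. We shall push $g$ off the $N$-simplices of $K$.

\emph{Step 1. The obstruction has a bounded primitive.} Let $\sigma$ be an $N$-simplex of $K$ and $\sigma^*$ the dual cocycle. Consider the real $(N-1)$-cochain $b=\sigma^*\Pi$ at scale $s$. By \eqref{prism},
\[
|b|\le N,\qquad\delta b=\sigma^*\gamma_\#-\sigma^*\mu_\#,\qquad|\sigma^*\mu_\#|\le\eta.
\]
Since $\sigma^*\gamma_\#$ is integral, $(A_{N-1})$ applies to $b$ modulo $\Z$. Lifting to $\R$, we obtain real cochains $w$ and $e$ at scale $r_1$ such that $u=b-\delta w-e$ is integral, $|w|\le1/2$, $|e|\le\epsilon$ and $\supp w\subset N_s(\supp b)$. The cochain $\sigma^*\gamma_\#-\delta u=\sigma^*\mu_\#+\delta e$ is integral and bounded by $1/2$, so it is zero. Thus $u_\sigma=u\lambda$ is an integral cochain on $L$ with
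\[
\delta u_\sigma=g^*\sigma^*,\qquad|u_\sigma|\le2N.
\]

Call $\sigma$ \emph{active} on a simplex $\tau$ of $L$ if $u_\sigma$ is nonzero on an $(N-1)$-face of $\tau$, possibly $\tau$ itself. We claim that then $g(\tau)\subset\sigma$, and no other simplex is active on $\tau$. Indeed, if $u(t)\ne0$, then $b(t)\ne0$ or $\delta w(t)\ne0$, so $t$ has an entry in $N_s(\supp b)$. Hence, for each vertex $v$ of $\tau$, the ball $B_{3s}(y_v)$ contains a tuple on which $b\ne0$. By the definition of $\Pi$, this ball meets $U_{v'}$ for each of the $N+1$ vertices $v'$ of $\sigma$. It can therefore meet no other $U_{v'}$. So $y_v$ determines $\sigma$, and $g(v)\in\sigma$.

\emph{Step 2. Modifying $g$.} We define $g':L\to K^{(N-1)}$. Put $g'=g$ on each simplex on which no $\sigma$ is active. If such a simplex $\tau$ has dimension $N$, then $g^*\sigma^*(\tau)=0$ for all $\sigma$, so $g(\tau)\subset K^{(N-1)}$.

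If $\sigma$ is active on an $(N-1)$-simplex $\tau$, replace $g|_\tau$ by a piecewise linear map $\tau\to\partial\sigma$ with the same boundary values, differing from $g|_\tau$ by $-u_\sigma(\tau)\in\pi_{N-1}(\partial\sigma)=\Z$. If $\sigma$ is active on an $N$-simplex $\tau$, the resulting map $\partial\tau\to\partial\sigma$ has degree $g^*\sigma^*(\tau)-\delta u_\sigma(\tau)=0$. So it extends to a piecewise linear map $\tau\to\partial\sigma$.

Make each choice depend only on the map of ordered simplices $g:\tau\to\sigma$ and on the values of $u_\sigma$ on the faces of $\tau$. These data range over a finite set determined by $N$. Hence $g'$ is $\Lambda$-Lipschitz on each simplex, for a constant $\Lambda$ depending only on $N$.

\emph{Step 3. The partition.} Let $\kappa(x)$ be a vertex at which $g'\nu(x)$ has its largest coordinate. That coordinate is at least $1/N$. If $A\subset X$ has diameter $\le r$, then $\nu(A)$ lies in one simplex, so $g'\nu(A)$ has diameter at most $\frac1{2N}$. Hence for any $x\in A$, every element of $\kappa(A)$ is a vertex of the carrier of $g'\nu(x)$. So $A$ meets at most $N$ fibers of $\kappa$.

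For every simplex $\tau$ of $L$, the sets $g(\tau)$ and $g'(\tau)$ lie in a common simplex of $K$. Hence $x$ is at a uniformly bounded distance from $U_{\kappa(x)}$, and the fibers of $\kappa$ are uniformly bounded.
\end{proof}

Lemma \ref{necessary} and downward induction with Lemma \ref{lower} give our criterion.

\begin{Proposition}\label{criterion}
Let $\as X<\infty$ and $n\ge1$. Then $\as X\le n$ if and only if $X$ satisfies $(A_k)$ for all $k\ge n$.
\end{Proposition}

\begin{Lemma}\label{assembly}
Let $\as X<\infty$ and $N\ge1$. Suppose that for every $r$ there exist:
\begin{enumerate}
\item a free chain complex $F$ in degrees $0,\dots,N-1$, with a basis of \emph{cells} and a bounded boundary map, augmented by sending each $0$-cell to $1$;
\item a bounded augmentation-preserving chain map $\Phi:C_*(X;r)\to F$;
\item sets $X_\sigma\subset X$ indexed by the cells, such that $X_\sigma\subset X_\tau$ when $\tau$ occurs in $\partial\sigma$, and $N_r(t)\subset X_\sigma$ when $\sigma$ occurs in $\Phi t$.
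\end{enumerate}
Suppose also that for each $p$ the family $\{X_\sigma:\dim\sigma=p\}$ satisfies $\as\le N-p$ uniformly. Then $\as X\le N$.
\end{Lemma}

\begin{proof}
We verify $(A_k)$ for $k\ge N$. Fix $r$ and $\epsilon$, and let $M\ge1$ bound $\Phi$ and the boundary map of $F$. For $0\le p<N$ we have $1\le N-p\le k-p$. So $\bigsqcup_{\dim\sigma=p}X_\sigma$ satisfies $(A_{k-p})$ by Lemma \ref{necessary}.

Put $r_{N-1}=r$ and $\epsilon_{N-1}=\epsilon/NM$. For $p=N-1,\dots,0$ in turn, let $s_p,\eta_p$ be given by $(A_{k-p})$ for $r_p,\epsilon_p$, and put $r_{p-1}=s_p$ and $\epsilon_{p-1}=\min\{\epsilon_p,\eta_p/M\}$.

Let $b$ be a $k$-cochain at scale $r_{-1}$ with $\|\delta b\|\le\epsilon_{-1}$. For each $p$-cell $\sigma$ we construct cochains $b_p(\sigma)$ and $w_p(\sigma)$ on $X_\sigma$, of degrees $k-p$ and $k-p-1$, and we extend the notation linearly in $\sigma$. We require
\[
b_0(\sigma)=b|_{X_\sigma},\qquad b_p(\sigma)=w_{p-1}(\partial\sigma)|_{X_\sigma},\qquad\|b_p(\sigma)-\delta w_p(\sigma)\|_{r_p}\le\epsilon_p.
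\]
The $w_0(\sigma)$ exist by $(A_k)$. Suppose that the $w_{p-1}$ are given. At scale $s_p$, the cochain $\delta b_p(\sigma)$ is within $M\epsilon_{p-1}\le\eta_p$ of $b_{p-1}(\partial\sigma)|_{X_\sigma}$. The latter is zero, because $\partial\partial\sigma=0$ or, when $p=1$, because $\partial\sigma$ has augmentation $0$. So $(A_{k-p})$ provides the $w_p(\sigma)$. All their supports lie within $\sum_ps_p$ of $\supp b$.

Put $\theta_p=(-1)^{p(p-1)/2}$, and define a cochain at scale $r$ by the cup product formula
\[
w(x_0,\dots,x_{k-1})=\sum_{p=0}^{N-1}\theta_p\,w_p\big(\Phi(x_0,\dots,x_p)\big)(x_p,\dots,x_{k-1}).
\]
By (3), this expression and those below are defined. For $t=(x_0,\dots,x_k)$ let
\begin{align*}
E_p&=b_p\big(\Phi(x_0,\dots,x_p)\big)(x_p,\dots,x_k),\\
E_p'&=(\delta w_p)\big(\Phi(x_0,\dots,x_p)\big)(x_p,\dots,x_k).
\end{align*}
Then $E_0=b(t)$ and $|E_p'-E_p|\le\epsilon/N$. Also $E_N=0$, as $F_N=0$.

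In the $p$-th summand of $\delta w(t)$, separate the faces that omit some $x_i$ with $i\le p$ from the others. After we add and subtract $w_p(\Phi(x_0,\dots,x_p))(x_{p+1},\dots,x_k)$, the two groups give $E_{p+1}$ and $(-1)^pE_p'$. Since $\theta_{p-1}+(-1)^p\theta_p=0$,
\[
\delta w(t)=\sum_p\theta_p\big(E_{p+1}+(-1)^pE_p'\big)=b(t)+\sum_p(-1)^p\theta_p(E_p'-E_p).
\]
Thus $\|b-\delta w\|_r\le\epsilon$, and $\supp w$ lies within $r+\sum_ps_p$ of $\supp b$. This proves $(A_k)$, and Proposition \ref{criterion} applies.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{Hurewicz}
Let $f:X\to Y$ be a bornologous map of metric spaces with $\as f\le n$. Then $\as X\le\as(Y\times\R^n)$. If $n\ge1$ and $\as Y<\infty$, then $\as(Y\times\R^n)=\hdim Y+n$.
\end{Theorem}

\begin{proof}
We may assume $\as Y<\infty$. The theorem of \cite{BDLM} settles the case $n=0$ and shows that $\as X<\infty$ in general. Let $n\ge1$ and $m=\hdim Y$, and let $\rho$ be a control function for $f$.

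Given $r$, take $\Phi_Y:C_*(Y;\rho(r))\to C_*(Y;s)$ vanishing in degrees $>m$, with locality constant $c$. Let $F$ be the part of $C_*(Y;s)$ in degrees $\le m$, and let $\Phi=\Phi_Yf_\#$. For a cell $\sigma=(y_0,\dots,y_p)$ put
\[
X_\sigma=\bigcap_if^{-1}\big(B_{c+\rho(r)}(y_i)\big).
\]
These sets satisfy $\as\le n$ uniformly, and $n\le m+n-p$. So Lemma \ref{assembly} applies with $N=m+n$. Together with \eqref{product}, it gives
\[
\as X\le\hdim Y+n\le\as(Y\times\R^n).
\]
The last assertion follows by taking $f$ to be the projection $Y\times\R^n\to Y$.
\end{proof}

In particular, every space of finite asymptotic dimension satisfies
\[
\hdim Y\le\as Y\le\as(Y\times\R)=\hdim Y+1.
\]

\begin{Theorem}\label{action}
Let a countable group $G$ with $\as G<\infty$ act on an acyclic CW complex $W$ by permuting its cells. Then
\[
\as G\le\sup_\sigma\big(\dim\sigma+\max\{1,\as G_\sigma\}\big),
\]
where $G_\sigma$ is the stabilizer of the cell $\sigma$.
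\end{Theorem}

\begin{proof}
Suppose that the right side is $N<\infty$, so that $\dim W\le N-1$. Since $C_*(G;r)$ is free over $\Z G$ and $W$ is acyclic, there is an equivariant augmentation-preserving chain map $\Phi:C_*(G;r)\to C_*(W)$. Say that $\sigma$ is \emph{under} $t$ if $\sigma$ lies in the smallest subcomplex of $W$ that carries $\Phi t$. The cells under some tuple form finitely many orbits. Let $F$ be their span, and let $X_\sigma$ be the union of the $N_r(t)$ with $\sigma$ under $t$.

There are finitely many orbits of tuples of degree $<N$, and finitely many cells under each tuple. Hence $X_\sigma$ is a finite union of right cosets of $G_\sigma$, and $\as X_\sigma\le\as G_\sigma\le N-\dim\sigma$. The estimate is uniform because $X_{g\sigma}=gX_\sigma$. Now apply Lemma \ref{assembly}.
\end{proof}

\section{Spaces with a Radial Combing}

Call $X$ \emph{radially combable} if it has a radial structure in which the sets $\{\ell\le i\}$ are bounded. This notion is close to the coherent combings of Engel and Wulff \cite{EW}. Wide annuli in such a space map to the product of a level with $\R$, so Theorem \ref{Hurewicz} can be used on them. We glue the resulting covers by the saturated unions of \cite{BD01}.

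\begin{Theorem}\label{combing}
If $X$ is radially combable and $\as X<\infty$, then $\as X=\hdim X$.
\end{Theorem}

\begin{proof}
By Proposition \ref{basic} we may assume $n=\hdim X\ge1$. Let $Z=\bigsqcup_{i\ge0}Z_i$. The finitely many levels omitted in Proposition \ref{levels} are bounded, and each admits a constant chain map concentrated in degree $0$. Hence $\hdim Z\le n-1$. Since $\as Z\le\as X<\infty$, Theorem \ref{Hurewicz} gives $\as Z\le\as(Z\times\R)\le n$.

For $\ell(x)\ge i$ put $P_ix=S_{\lfloor\ell(x)\rfloor-i}\,x\in Z_i$. The maps $P_i$ have a common control function, and $d(x,P_ix)\le C(\ell(x)-i)$. Fix $r$ and an integer $a>\rho(r)$. For an integer $L>a$, cut $X$ into the sets
\[
O_i=\ell^{-1}[iL,iL+a),\qquad E_i=\ell^{-1}[iL+a,(i+1)L),\qquad i\ge0.
\]

The maps $(P_{iL},\ell):E_i\to Z\times\R$ have a control function independent of $i$ and $L$, and distinct $E_i$ are more than $r$ apart. Pull back a suitable cover of $Z\times\R$ to each $E_i$. We obtain $r$-disjoint families $\sU^0,\dots,\sU^n$ covering $\bigcup_iE_i$, and a number $D$ independent of $L$, such that $\ell$ varies by at most $D$ on each member. The members have diameter at most $B=D+2CL$. Now fix $L>D+3a$.

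Since $O_i\subset N_{Ca}(Z_{iL})$, the sets $O_i$ satisfy $\as\le n$ uniformly. Cover each $O_i$ by $(B+2r)$-disjoint families $\sV_i^0,\dots,\sV_i^n$ of subsets of $O_i$, with a common bound on diameters. Each family $\sV^j=\bigcup_i\sV_i^j$ is $r$-disjoint.

A member of $\sU^j$ comes within $r$ of at most one member of $\sV^j$. Two members of the same $\sV_i^j$ are excluded by $(B+2r)$-disjointness. Members lying in different $O_i$ are excluded because $D+2a<L-a$. Enlarge each $V\in\sV^j$ by the members of $\sU^j$ within $r$ of it, and keep the remaining members of $\sU^j$. This produces $n+1$ uniformly bounded $r$-disjoint families that cover $X$.
\end{proof}

\begin{Corollary}\label{npc}
Let $G$ be virtually of type $FP$, with $\as G<\infty$. If $G$ is a $\mathrm{CAT}(0)$ group, a hierarchically hyperbolic group or an automatic group, then $\as G=\vcd G$.
\end{Corollary}

\begin{proof}
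By Proposition \ref{groups} and Theorem \ref{combing}, it suffices to find a radially combable space coarsely equivalent to $G$.

A hierarchically hyperbolic group acts properly and coboundedly on an injective metric space \cite{HHP}. In an injective space \cite{La}, as in a $\mathrm{CAT}(0)$ space, one can choose constant-speed geodesics $c_x:[0,1]\to X$ from a base point $o$ to each $x$ so that $d(c_x(u),c_y(u))\le d(x,y)$ for all $u$. Let $\ell(x)=d(o,x)$, and let $S_jx$ be the point of $c_x$ at distance $\max\{0,\ell(x)-j\}$ from $o$. The maps $S_j$ are $2$-Lipschitz, so this is a radial combing.

If $G$ is automatic, take an automatic structure with unique normal forms. Let $\ell(g)$ be the length of the normal form of $g$, and obtain $S_jg$ by deleting its last $j$ letters. The function $\ell$ is Lipschitz by the bounded length difference lemma \cite[Chapter 2]{ECH}. The fellow traveler property then makes the $S_j$ uniformly Lipschitz. A prefix of a normal form can be completed to a normal form by boundedly many letters. So $\ell(S_jg)$ is within a constant of $\ell(g)-j$ for $j\le\ell(g)$.
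\end{proof}

\begin{Corollary}\label{mcg}
If $G$ is a finitely generated Coxeter group, or the mapping class group of an orientable surface of finite type, then $\as G=\vcd G$. For a surface of genus $g$ with $p$ punctures this number is $4g-5$ if $g\ge2$ and $p=0$, and $4g-4+p$ if $g,p\ge1$.
\end{Corollary}

\begin{proof}
Coxeter groups are $\mathrm{CAT}(0)$ and virtually of type $FP$ \cite{Da}, and they have finite asymptotic dimension \cite{DJ}. Mapping class groups are automatic \cite{Mo} and have finite asymptotic dimension \cite{BBF}. They are virtually of type $FP$, with the stated $\vcd$ \cite{Ha}.
\end{proof}

\section{Extensions and Arithmetic Groups}

The extension theorem of \cite{BD06,DS} states that $\as G\le\as H+\as K$. When $\as K\ge1$, the quotient can be measured homologically.

\begin{Theorem}\label{extension}
Let $1\to K\to G\to H\to1$ be an exact sequence of countable groups with $\as H<\infty$. Then
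\[
\as G\le\hdim H+\max\{1,\as K\}\le\hd H+\max\{1,\as K\}.
\]
\end{Theorem}

\begin{proof}
The map $G\to H$ is bornologous. The preimages of its $R$-balls are isometric to one another and coarsely equivalent to $K$. Apply Theorem \ref{Hurewicz} and Proposition \ref{groups}.
\end{proof}

Taking $K$ trivial, and using the formula for $\as(Y\times\R)$, we obtain the following.

\begin{Corollary}\label{plusone}
A countable group $G$ with $\as G<\infty$ satisfies $\as G\le\hd G+1$. If $G$ is also virtually of type $FP$, then
\[
\vcd G\le\as G\le\as(G\times\Z)=\vcd G+1.
\]
\end{Corollary}

For such groups, the formula $\as(G\times\Z)=\as G+1$ asked for in \cite{Dr09} is therefore equivalent to $\as G=\vcd G$.

For arithmetic groups we check $(A_n)$ directly. If $\Gamma$ has a finite classifying space and $n=\cd\Gamma\ge1$, then $\Z$ has a resolution $P$ of length $n$ by finitely generated free modules \cite[VIII.6]{Br}. The module $D(\Gamma)=H^n(\Gamma;\Z\Gamma)$ is the cokernel of the last coboundary map $\delta_\Gamma$ on the finitely supported cochains of $P$. We let $\Gamma$ act on it by left translation.

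\begin{Lemma}\label{module}
Let $H_1,\dots,H_m$ be subgroups of $\Gamma$, where all these groups have finite classifying spaces, $\as\Gamma<\infty$, and $\as H_i=\cd H_i\ge1$. Suppose that $D(\Gamma)$ is generated as a $\Gamma$-module by the images of $H_i$-homomorphisms $D(H_i)\to D(\Gamma)$. Then $\as\Gamma=\cd\Gamma$.
\end{Lemma}

\begin{proof}
View the elements of a finitely generated free $\Z\Gamma$-module as finitely supported functions on finitely many copies of $\Gamma$. A homomorphism $d:A\to A'$ of such modules also acts on $\T$-valued functions of arbitrary support. It increases norms by a bounded factor and supports by a bounded distance. Call $d$ \emph{approximable} if for each $\epsilon$ there is an $s$ such that every $\T$-valued function $z$ on the $\Z$-basis of $A'$ is within $\epsilon$ of some $dw$ with $\supp w\subset N_s(\supp z)$. We use three facts.

(a) \emph{The map $\delta_\Gamma$ is approximable if and only if $\Gamma$ satisfies $(A_n)$, where $n=\cd\Gamma$.} Take $\alpha,\beta,h'$ as in Proposition \ref{groups}, and an equivariant homotopy $1-\alpha\beta=\partial h''+h''\partial$. At any fixed scale these maps are bounded and local. Below, $\approx$ denotes an error that can be made as small as we like.

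If $z$ is a $\T$-valued cochain on $P_n$, then $z\beta$ is a cocycle. So $(A_n)$ gives $z\beta\approx\delta w$, and then $z\approx\delta(w\alpha+zh')$. Conversely, let $\delta b$ be small. Approximability gives $b\alpha\approx\delta w$, and then
\[
b=b\alpha\beta+\delta(bh'')+(\delta b)h''\approx\delta(w\beta+bh'').
\]
In both directions the supports grow by a bounded distance.

(b) \emph{Approximability passes to finite direct sums, and to maps induced from a subgroup $H$.} For the latter, work on each left coset of $H$ separately.

(c) \emph{If $d_1:A_1\to A_1'$ is approximable and $\operatorname{coker}d$ is a quotient of $\operatorname{coker}d_1$, then $d$ is approximable.} By freeness, the quotient map lifts to $q':A_1'\to A'$ and $q:A_1\to A$ with $q'd_1=dq$. There are also $j:A'\to A_1'$ and $k:A'\to A$ with $1=q'j+dk$. If $jz\approx d_1w$, then $z\approx d(qw+kz)$.

By Lemma \ref{necessary} and (a), each $\delta_{H_i}$ is approximable. The module $D(\Gamma)$ is a quotient of $\bigoplus_i\Z\Gamma\otimes_{\Z H_i}D(H_i)$. So $\delta_\Gamma$ is approximable by (b) and (c), and $\Gamma$ satisfies $(A_n)$. Since $\hdim\Gamma=n$, Lemma \ref{necessary} gives $(A_k)$ for $k>n$. Propositions \ref{criterion} and \ref{basic} give $\as\Gamma=n$.
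\end{proof}

\begin{Theorem}\label{arithmetic}
Let $\mathbf G$ be a connected semisimple $\Q$-group with symmetric space $X$, and let $\Gamma<\mathbf G(\Q)$ be arithmetic. Then
\[
\as\Gamma=\vcd\Gamma=\dim X-\rank_\Q\mathbf G.
\]
\end{Theorem}

\begin{proof}
The group $\Gamma$ acts properly on $X$, so $\as\Gamma\le\dim X$ by \cite{CG}. Passing to finite index, we may assume that $\Gamma$ is torsion-free and lies in the identity component of $\mathbf G(\R)$. Put $l=\rank_\Q\mathbf G$. By Borel and Serre \cite{BS}, $\Gamma$ has a finite classifying space and $\cd\Gamma=\dim X-l$. If $l=0$ we are done, since $\cd\Gamma\le\as\Gamma$.

Let $l\ge1$. Again by \cite{BS}, $D(\Gamma)$ is the Steinberg module $\St(\mathbf G)$, the top reduced homology of the Tits building of $\mathbf G$ over $\Q$. By the Solomon--Tits theorem, it is spanned by the fundamental classes $[A]$ of apartments. As $D(\Gamma)$ is finitely generated, finitely many of these generate it over $\Z\Gamma$. So it suffices to place each $[A]$ in the image of a map of the kind allowed in Lemma \ref{module}.

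Let $\mathbf S$ be the maximal $\Q$-split torus of $A$, and let $\alpha$ be a non-multipliable root. By \cite[Th\'eor\`eme 7.2]{BT}, $\mathbf S$ is a maximal torus of a split reductive $\Q$-subgroup whose roots are the non-multipliable roots. This gives a $\Q$-morphism $\phi:\SL_2\to\mathbf G$ with finite kernel. It sends the diagonal torus into $\mathbf S$, the two unipotent subgroups into the root groups $U_{\pm\alpha}$, and the Weyl element $\omega$ to a representative of the reflection in $\alpha$.

The group $U_{\pm\alpha}(\Q)$ fixes the half-apartment $A^\pm$ of $\pm\alpha$ pointwise. Let $a$ be the part of the cycle $[A]$ carried by $A^+$. The upper triangular subgroup of $\SL_2(\Q)$ fixes $a$. All of $\SL_2(\Q)$ fixes $\partial a$, which is carried by the wall $A^+\cap A^-$ (when $l=1$, $\partial$ is the augmentation). Hence $g\cdot\infty\mapsto\phi(g)a$ induces an $\SL_2(\Q)$-equivariant map
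\[
\St(\SL_2)=\ker\big(\Z[\mathbb P^1(\Q)]\to\Z\big)\longrightarrow\St(\mathbf G).
\]
Its image contains $a-\phi(\omega)a=[A]$.

Choose a torsion-free subgroup $H$ of finite index in $\SL_2(\Z)$ with $\phi(H)\subset\Gamma$. Then $\phi$ is injective on $H$. The group $H$ is finitely generated and free, so $\as H=\cd H=1$, and $D(H)=\St(\SL_2)$ by \cite{BS}. Lemma \ref{module} completes the proof.
\end{proof}

For example, $\as\SL_n(\Z)=n(n-1)/2$ and $\as\mathrm{Sp}_{2g}(\Z)=g^2$.

\begin{thebibliography}{99}

\bibitem{BHS} J.~Behrstock, M.~Hagen, and A.~Sisto, \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. London Math. Soc. \textbf{114} (2017).

\bibitem{BD01} G.~Bell and A.~Dranishnikov, \emph{On asymptotic dimension of groups}, Algebr. Geom. Topol. \textbf{1} (2001).

\bibitem{BD06} \bysame, \emph{A Hurewicz-type theorem for asymptotic dimension and applications to geometric group theory}, Trans. Amer. Math. Soc. \textbf{358} (2006).

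\bibitem{BD08} \bysame, \emph{Asymptotic dimension}, Topology Appl. \textbf{155} (2008).

\bibitem{BF} G.~Bell and K.~Fujiwara, \emph{The asymptotic dimension of a curve graph is finite}, J. London Math. Soc. \textbf{77} (2008).

\bibitem{BBF} M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973).

\bibitem{BT} A.~Borel and J.~Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES \textbf{27} (1965).

\bibitem{BDLM} N.~Brodskiy, J.~Dydak, M.~Levin, and A.~Mitra, \emph{A Hurewicz theorem for the Assouad--Nagata dimension}, J. London Math. Soc. \textbf{77} (2008).

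\bibitem{Br} K.~Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem{BL} S.~Buyalo and N.~Lebedeva, \emph{Dimensions of locally and asymptotically self-similar spaces}, St. Petersburg Math. J. \textbf{19} (2008).

\bibitem{CG} G.~Carlsson and B.~Goldfarb, \emph{On homological coherence of discrete groups}, J. Algebra \textbf{276} (2004).

\bibitem{Da} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{Dr08} A.~Dranishnikov, \emph{On asymptotic dimension of amalgamated products and right-angled Coxeter groups}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{Dr09} \bysame, \emph{Cohomological approach to asymptotic dimension}, Geom. Dedicata \textbf{141} (2009); arXiv:math/0608215.

\bibitem{DJ} A.~Dranishnikov and T.~Januszkiewicz, \emph{Every Coxeter group acts amenably on a compact space}, Topology Proc. \textbf{24} (1999).

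\bibitem{DS} A.~Dranishnikov and J.~Smith, \emph{Asymptotic dimension of discrete groups}, Fund. Math. \textbf{189} (2006).

\bibitem{EW} A.~Engel and C.~Wulff, \emph{Coronas for properly combable spaces}, arXiv:1711.06836.

\bibitem{ECH} D.~Epstein, J.~Cannon, D.~Holt, S.~Levy, M.~Paterson, and W.~Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{HHP} T.~Haettel, N.~Hoda, and H.~Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. \textbf{27} (2023).

\bibitem{HS} M.~Hagen and A.~Sisto, \emph{Coarse embeddings of products of trees as quasi-isometry invariants}, arXiv:2607.08356.

\bibitem{Ha} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. \textbf{84} (1986).

\bibitem{Ji} L.~Ji, \emph{Asymptotic dimension and the integral $K$-theoretic Novikov conjecture for arithmetic groups}, J. Differential Geom. \textbf{68} (2004).

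\bibitem{La} U.~Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. \textbf{5} (2013).

\bibitem{Ma} A.~Margolis, \emph{Coarse homological invariants of metric spaces}, arXiv:2411.04745.

\bibitem{Mo} L.~Mosher, \emph{Mapping class groups are automatic}, Ann. of Math. \textbf{142} (1995).

\bibitem{Ts} P.~Tselekidis, \emph{Asymptotic dimension of graphs of groups and one-relator groups}, Algebr. Geom. Topol. \textbf{23} (2023).

\bibitem{Ts2} \bysame, \emph{Asymptotic dimension of Artin groups and a new upper bound for Coxeter groups}, arXiv:2203.05746.

\end{thebibliography}

\end{document}
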